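\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}

\begin{document}
\title[Dynamical scaling for Smoluchowski's equation]{Dynamical scaling for Smoluchowski's coagulation equation with the kernels $xy^{-\alpha}+x^{-\alpha}y$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dynamical scaling problem for Smoluchowski's coagulation equation is solved for the kernels $K(x,y)=xy^{-\alpha}+x^{-\alpha}y$, for all $\alpha>0$, and thus in every homogeneity less than one. The self-similar profiles of given mass form a one-parameter family, and their domains of attraction are characterised by regular variation. In particular, all solutions with finite second moment converge to the same profile. A L\'evy--Khintchine representation of the solutions emerging from dust is also obtained.
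\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

When particles of sizes $x$ and $y$ merge at the rate $K(x,y)$, their size distribution $f(t,x)$ is governed, at the mean-field level, by Smoluchowski's coagulation equation
\begin{equation}
\partial_t f(t,x)=\frac12\int_0^x K(y,x-y)f(t,y)f(t,x-y)\,\dd y-f(t,x)\int_0^\infty K(x,y)f(t,y)\,\dd y . \label{a1}
\end{equation}
If $K$ is homogeneous of degree $\lambda<1$, the \textsl{dynamical scaling hypothesis} \cite{vDE88} predicts that
\begin{equation}
\sigma(t)^2 f(t,\sigma(t)x)\longrightarrow\varphi(x)\quad\text{as } t\to\infty,\qquad \sigma(t):=t^{1/(1-\lambda)}, \label{a2}
\end{equation}
where, for rapidly decaying initial data, the profile $\varphi$ depends only on $K$ and on the total mass.

A complete theory exists for the kernels $2$, $x+y$, and $xy$, for which the Laplace transform solves \eqref{a1} explicitly. For these kernels, Menon and Pego found all profiles and their domains of attraction \cite{MP04}. Building on Bertoin's classification of eternal solutions \cite{Be02}, they also described all subsequential scaling limits \cite{MP08}. Much less is known for other kernels. Profiles exist in considerable generality \cite{EMRR05,FL05}. Their uniqueness is established for small perturbations of the constant kernel \cite{NTV15,Th19} and, by Lauren\c{c}ot \cite{La18}, for the inverse power law kernels $2(xy)^{-\alpha}$, the time-dependent problem being left open there. The convergence \eqref{a2} is proved by Ca\~nizo and Throm \cite{CT21} for small bounded perturbations of the constant kernel of homogeneity zero, while it may fail for the diagonal kernel \cite{LNV18}. Finally, for kernels with $\lambda<1$ which grow linearly in the larger size, Bonacini, Niethammer, and Vel\'azquez \cite{BNV17} constructed profiles with finite mass and tails $x^{-2-\rho}$ for small $\rho>0$.

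In this paper we obtain the counterpart of the theory of \cite{Be02,MP04,MP08}, with no smallness assumption, for the kernels
\begin{equation}
K(x,y):=x\,k(y)+y\,k(x),\qquad k(x):=x^{-\alpha},\qquad \alpha>0. \label{a3}
\end{equation}
A particle of size $x$ is here activated at the rate $k(x)$ and then joins a partner chosen in proportion to its mass. These are the model kernels of the class studied in \cite{BNV17}. Their homogeneity $\lambda=1-\alpha$ takes every value in $(-\infty,1)$, and $\sigma(t)=t^{1/\alpha}$.

We normalise the mass to one and work with measure-valued solutions (Definition~\ref{defb}), so that the discrete equation is included. We write $M_r(f):=\int x^r f(\dd x)$. For measures of mass one, $f_n\to f$ means that the probability measures $xf_n$ converge weakly to $xf$ on $(0,\infty)$; for solutions, it means that $f_n(t)\to f(t)$ for all $t>0$. For $a>0$ we put
\begin{equation}
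f_a(t,x):=a^2f(a^\alpha t,ax), \label{a4}
\end{equation}
with the usual interpretation for measures. The left-hand side of \eqref{a2} is thus $f_{\sigma(t)}(1)$. A \textsl{scaling profile} is the value at $t=1$ of a solution such that $f_a=f$ for all $a>0$.

\begin{theorem}\label{thm1}
Let $\alpha>0$ and let $K$ be given by \eqref{a3}. For each $\rho\in(0,1]$ there is a unique scaling profile $\varphi_\rho$ such that $\alpha M_{1-\alpha}(\varphi_\rho)=\rho/(1+\rho)$, and there are no other scaling profiles. Each $\varphi_\rho$ belongs to $\mathcal{C}^1(0,\infty)$. All moments of $\varphi_1$ are finite, while, for $\rho<1$, there is $c_\rho>0$ such that $\int_x^\infty y\varphi_\rho(y)\,\dd y\sim c_\rho x^{-\rho}$ as $x\to\infty$.
\end{theorem}

Our main result identifies the domains of attraction. It allows for any continuous rate $k$ such that
\begin{equation}
\kappa^{-1}\le x^\alpha k(x)\le\kappa,\qquad x>0, \label{a5}
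\end{equation}
for some $\kappa\ge1$, and $x^\alpha k(x)\to1$ as $x\to\infty$.

\begin{theorem}\label{thm2}
Let $\alpha>0$ and $K(x,y)=xk(y)+yk(x)$ with $k$ as above. Let $f$ be a solution whose initial condition $f^{in}$ is an arbitrary measure of mass one. Then $f_{\sigma(t)}(1)$ converges to a measure of mass one as $t\to\infty$ if and only if
\begin{equation}
z\longmapsto\int_{(0,z]}x^2f^{in}(\dd x)\quad\text{is regularly varying at infinity with index } 1-\rho \label{a6}
\end{equation}
for some $\rho\in(0,1]$, and the limit is then $\varphi_\rho$. In particular, \eqref{a2} holds with $\varphi=\varphi_1$ whenever $M_2(f^{in})<\infty$.
\end{theorem}

Both theorems follow from a description of the solutions which \textsl{emerge from dust}, meaning that $xf(t)$ converges weakly to $\delta_0$ as $t\to0$. Set
\begin{equation}
\Psi(t,p):=\int_0^\infty\big(e^{-px}-1+px\big)f(t,\dd x),\qquad p\ge0, \label{a7}
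\end{equation}
and let $\Phi(t,\cdot)$ be the inverse function of $\Psi(t,\cdot)$. Let $\LL$ be the set of L\'evy--Khintchine exponents
\[
\Psi(p)=\int_{[0,\infty)}\frac{e^{-px}-1+px}{x^2}\,V(\dd x),\qquad V\ge0,\qquad \Psi(1)=1,
\]
endowed with pointwise convergence.

\begin{theorem}\label{thm3}
Let $\alpha>0$ and let $K$ be given by \eqref{a3}. The formula
\begin{equation}
\Psi_f(p):=\lim_{t\to0}\Psi\big(t,\Phi(t,1)p\big) \label{a8}
\end{equation}
defines a bicontinuous bijection from the set of solutions emerging from dust onto $\{\Psi\in\LL:\ \Psi(p)/p\to\infty\text{ as }p\to\infty\}$. Moreover, $\Psi_{f_a}(p)=a\Psi_f\big(\Psi_f^{-1}(1/a)\,p\big)$ for $a>0$.
\end{theorem}

The dynamics of these solutions in self-similar variables is therefore conjugate to a dilation. For instance, a multiple of $V=\sum_{n\in\mathbb Z}2^{n/2}\delta_{2^n}$ yields a solution which is periodic in $\log t$ in these variables without being self-similar.

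Let us describe the proof. As for the additive kernel \cite{Be02,MP04}, the Laplace variable is transported along the characteristics $t\mapsto\Phi(t,q)$. Their speed is now a nonlocal functional of $\Psi$, so that they do not solve the equation, but they suffice to construct the invariant $\Psi_f$ (Section~\ref{sec2}). The main difficulty is to show that $\Psi_f$ determines $f$. To this end, we linearise \eqref{a1} around an arbitrary solution and convolve the perturbation with the renewal measure of the mass distribution $xf(t)$. The new unknown turns out to solve a closed Volterra equation, which is non-expansive in a weighted $L^1$-norm for every $\alpha>0$ (Section~\ref{sec3}). The theorems are deduced in Section~\ref{sec4}.

The idea of seeking an exact $L^1$-cancellation for a transformed unknown comes from the stationary argument in \cite{La18}. Renewal-type series also underlie the explicit solution of min-driven clustering \cite{GM03,MNP10}. The factorisation used here requires the linear factor in \eqref{a3}, and does not apply to the kernel $2(xy)^{-\alpha}$ itself.

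Throughout the paper, $\beta:=\min\{\alpha,1\}$, $\sigma=\sigma(t)$, and $*$ is the convolution on $[0,\infty)$. Unless otherwise stated, the positive constants $c$ and $C$ depend only on $\alpha$ and $\kappa$.

\section{Solutions and Their Exponents}\label{sec2}

In this section, $k$ is any continuous function satisfying \eqref{a5}.

\begin{definition}\label{defb}
A solution is a family $(f(t))_{t>0}$ of non-negative measures on $(0,\infty)$ such that $M_1(f(t))=1$, $M_{-\alpha}(f(t))$ is locally bounded on $(0,\infty)$, and
\begin{equation}
\frac{\dd}{\dd t}\int\vartheta\,\dd f=\iint x\,k(y)\big[\vartheta(x+y)-\vartheta(x)-\vartheta(y)\big]f(\dd x)f(\dd y) \label{b1}
\end{equation}
holds, in integrated form, for all bounded Borel functions $\vartheta$. It has initial condition $f^{in}$ if $f(t)\to f^{in}$ as $t\to0$. It is regular if, in addition, $M_{-\alpha}(f(t))$ is bounded on $(0,\infty)$.
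\end{definition}

By \eqref{b1}, solutions are locally Lipschitz continuous in time for the total variation norm. For regular solutions this holds up to $t=0$, with $f(0)=f^{in}$.

\begin{lemma}\label{lemb1}
Let $f$ be a solution. Then $M_{-\alpha}(f(t))$ is non-increasing, and there are constants $C_r$ and $\varepsilon_0>0$, independent of $f$, such that
\begin{equation}
M_r(f(t))\le C_r\,\sigma^{r-1}\quad(r\le1),\qquad \int_{(0,\varepsilon_0\sigma)}x\,f(t,\dd x)\le\frac12 . \label{b2}
\end{equation}
\end{lemma}

\begin{proof}
Let $m\ge0$, $\vartheta(x):=\min\{x^{-m},N\}$, and $I:=\int\vartheta\,\dd f$. Since $\vartheta$ is non-increasing and $x^{1+m}\vartheta(x)\le x$, \eqref{b1} and H\"older's inequality give
\[
\kappa I'\le-\int x^{-\alpha}\vartheta\,\dd f\le-I^{1+\alpha/(1+m)} .
\]
We integrate and let $N\to\infty$ to obtain the monotonicity and the bound for $r=-m$. The other bounds follow from $M_r\le M_0^{1-r}$ for $r\in(0,1]$ and $\int_{(0,z)}x\,\dd f\le zM_0$.
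\end{proof}

The function $\Psi(t,\cdot)$ is convex, and $\partial_p\Psi=\int(1-e^{-px})x\,\dd f$ is concave and increases from $0$ to $1$. Hence $\Phi(t,q)\ge q$ and
\begin{equation}
\min\{r,r^2\}\le\frac{\Psi(t,rp)}{\Psi(t,p)}\le\max\{r,r^2\},\qquad r,p>0. \label{b3}
\end{equation}
The elements of $\LL$ also satisfy \eqref{b3}, so that their convergence is equivalent to that of their inverses. The choice $\vartheta(x)=e^{-px}-1$ in \eqref{b1} gives
\begin{equation}
\partial_t\Psi=P\,\partial_p\Psi,\qquad \partial_t\Phi=-P(t,\Phi),\qquad P(t,p):=\int(1-e^{-px})k(x)f(t,\dd x). \label{b4}
\end{equation}
Moreover, $\partial_p\Psi\ge(1-e^{-\varepsilon_0\sigma p})/2$ by \eqref{b2}, and therefore
\begin{equation}
\sigma\Phi(t,q)\le C\big(\sqrt{\sigma q}+\sigma q\big). \label{b5}
\end{equation}

\begin{lemma}\label{lemb2}
For every solution $f$, the limit \eqref{a8} exists and belongs to $\LL$. Its inverse $T_f$ satisfies
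\begin{equation}
\left|\log\frac{\Phi(t,q)}{\Phi(t,q_*)}-\log\frac{T_f(q)}{T_f(q_*)}\right|\le C(\sigma q_*)^{\beta/2},\qquad 0<q\le q_*\le\frac1{\sigma}. \label{b6}
\end{equation}
Furthermore, the following are equivalent: $f$ emerges from dust; $\Phi(t,1)\to\infty$ as $t\to0$; $\Psi_f(p)/p\to\infty$ as $p\to\infty$.
\end{lemma}

\begin{proof}
Since $0\le1-(1-e^{-z})/z\le z^\beta$ and $1+\beta-\alpha\le1$, \eqref{b2} yields
\[
0\le\int xk\,\dd f-\frac{P(t,p)}p\le\kappa p^\beta M_{1+\beta-\alpha}(f)\le\frac{C(\sigma p)^\beta}t .
\]
By \eqref{b4} and \eqref{b5}, the time derivative of $\log(\Phi(t,q)/\Phi(t,q_*))$ is then bounded by $C(\sigma q_*)^{\beta/2}/t$ when $q\le q_*\le1/\sigma$. This bound is integrable at $t=0$. Thus $T_f(q):=\lim_{t\to0}\Phi(t,q)/\Phi(t,1)$ exists and satisfies \eqref{b6}, and \eqref{a8} holds with $\Psi_f=T_f^{-1}$.

As a pointwise limit of elements of $\LL$, $\Psi_f$ has a completely monotone second derivative. Also, $\Phi(1,q)/q\to\infty$ as $q\to0$, so that $\Psi_f(0)=\Psi_f'(0)=0$ by \eqref{b6}. Bernstein's theorem now gives $\Psi_f\in\LL$.

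The solution emerges from dust if and only if $\Psi(t,\cdot)\to0$ as $t\to0$, which means $\Phi(t,1)\to\infty$ by \eqref{b3}. Since $\Psi(t,p)\le p$, we have $\Psi_f(p)/p\le\lim_{t\to0}\Phi(t,1)$. Conversely, if $\Psi_f(p)\le Ap$ for all $p$, then \eqref{b5} and \eqref{b6} give $\Phi(t,1)\le C\Phi(t,1/\sigma)/T_f(1/\sigma)\le CA$ for $t\le1$.
\end{proof}

We call $\Psi_f$ the \textsl{exponent} of $f$. If $f$ has initial condition $f^{in}$, then, with obvious notation,
\begin{equation}
T_f=\Phi^{in}/\Phi^{in}(1). \label{b7}
\end{equation}

\begin{lemma}\label{lemb3}
Let $k_n$ satisfy \eqref{a5} and converge locally uniformly to $k$, and let $f_n$ be a solution for the rate $k_n$.
\begin{itemize}
\item[(i)] If $f_n$ converges to a solution $f$, then $\Psi_{f_n}\to\Psi_f$.
\item[(ii)] If $\Psi_{f_n}$ converges in $\LL$, then a subsequence of $(f_n)$ converges to a solution $f$ for the rate $k$.
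\item[(iii)] If $f_n$ has initial condition $f_n^{in}$ and $f_n^{in}\to f^{in}$, then (ii) applies and $f$ has initial condition $f^{in}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) This follows from \eqref{b6} with $t$ small.

(ii) Fix $t>0$ and $q\le1/\sigma$. By \eqref{b6}, $\Phi_n(t,q)\ge p_n:=cT_{f_n}(q)/(\sigma T_{f_n}(1/\sigma))$, whence
\[
\int_{[1/p_n,\infty)}x\,f_n(t,\dd x)\le e\,\frac{\Psi_n(t,p_n)}{p_n}\le\frac{eq}{p_n}.
\]
The limit $T$ of $T_{f_n}$ satisfies $T(q)/q\to\infty$ as $q\to0$, so that $(xf_n(t))$ is tight at infinity. Lemma~\ref{lemb1} bounds all negative moments and makes $(f_n)$ locally equi-Lipschitz in time. Along a subsequence, $f_n(t)$, $xf_n(t)$, and $k_nf_n(t)$ thus converge weakly for all $t>0$. We pass to the limit in \eqref{b1} for bounded continuous $\vartheta$, which suffices because \eqref{b1} is an identity between finite measures.

(iii) The exponents converge by \eqref{b7}. Since $\partial_t\Psi_n\ge0$, we have $\Psi(t,\cdot)\ge\Psi^{in}$, so that $\ell:=\lim_{t\to0}\Phi(t,1)\le\Phi^{in}(1)$. By (i), $\Psi(t,p)\to\Psi^{in}(p\,\Phi^{in}(1)/\ell)$ as $t\to0$. Now $\Psi(t,p)\le p$, while $\Psi^{in}(p)/p\to1$ as $p\to\infty$. Hence $\ell=\Phi^{in}(1)$ and $f(t)\to f^{in}$.
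\end{proof}

\begin{proposition}\label{propb}
Every measure $f^{in}\ge0$ of mass one is the initial condition of a solution, which can be chosen regular if $M_{-\alpha}(f^{in})<\infty$. Every $\Psi\in\LL$ is the exponent of a solution.
\end{proposition}

\begin{proof}
Global mass-conserving solutions exist when $K\le C(x+y)$ and $M_0(f^{in})+M_2(f^{in})<\infty$ \cite{No99}. This covers data with compact support in $(0,\infty)$, since sizes only increase. For general $f^{in}$, we apply Lemma~\ref{lemb3} to its normalised restrictions to $[1/n,n]$ and use the monotonicity of $M_{-\alpha}$.

Given $\Psi\in\LL$ with measure $V$, define $V_n$ by moving to $1/n$ the part of $V$ in $[0,1/n]$ and discarding its part in $(n,\infty)$. The image of $x^{-2}V_n$ under a suitable dilation has mass one. By \eqref{b7}, the exponents of the corresponding solutions converge to $\Psi$, and Lemma~\ref{lemb3} applies again.
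\end{proof}

\section{Stability}\label{sec3}

In this section $k(x)=x^{-\alpha}$. For $L>0$, let $E_L$ be the Banach space of signed measures $\mu$ on $(0,L]$ with finite norm $\int k\,\dd|\mu|$. Multiplication by $e^{-tk}$ is a strongly continuous contraction semigroup on $E_L$.

If $f$ is a regular solution, then $\dd M_0(f)/\dd t=-M_{-\alpha}(f)$. Hence, as in the classical treatment of the additive kernel, $g(t):=e^{-M_0(f(t))x}f(t)$ solves an equation which is closed on each interval $(0,L]$, namely
\begin{equation}
\partial_tg=(kg)*(xg)-kg. \label{c1}
\end{equation}
Since $k$ decreases, the convolution term is a bounded bilinear map on $E_L$. Thus $g$ is the unique mild solution to \eqref{c1} in $\mathcal{C}([0,\infty);E_L)$ with initial value $g(0)$, and it depends smoothly on $g(0)$. Moreover, $M_0(f(t))$ is the only number $s$ such that $\int xe^{sx}g(t,\dd x)=1$. Regular solutions are therefore determined by their initial condition.

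We now fix two regular solutions $f^0$ and $f^1$. For $\theta\in[0,1]$, let $f^\theta$ be the regular solution with initial condition $(1-\theta)f^0(0)+\theta f^1(0)$. Then $g^\theta$ is of class $\mathcal{C}^1$ in $\theta$ with values in each $E_L$. By Lemmas~\ref{lemb1} and~\ref{lemb3} and uniqueness, $M_0(f^\theta(1))$ is continuous in $\theta$. We often omit the superscript $\theta$.

The linearised equation can be factorised as follows.

\begin{lemma}\label{lemc1}
We have $\partial_\theta g=(xg)*u-u$, where $u\in\mathcal{C}([0,\infty);E_L)$ for all $L$, with bounds uniform in $\theta$ on bounded time intervals, and
\begin{equation}
\partial_tu=k\big[(xg)*u-u\big]+(kg)*(xu)-(xkg)*u. \label{c2}
\end{equation}
\end{lemma}

\begin{proof}
Apart from $-ku$, the terms of \eqref{c2} are bounded operators on $E_L$, because $k(x+y)^2\le k(x)k(y)$. Let $u$ be the mild solution to \eqref{c2} with initial value $u(0):=-\sum_{n\ge0}(xg(0))^{*n}*\partial_\theta g(0)$. This series converges as $M_1(g(0))<1$.

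Put $J:=xg-\delta_0$ and $w:=J*u$, so that $w(0)=\partial_\theta g(0)$. Multiplication by $x$ is a derivation for the convolution product, and $\partial_tg=(kg)*J$. Hence $\partial_tJ=(xkg)*J+(kg)*(xJ)$. Differentiating in total variation on $(0,L]$, we find
\begin{align*}
\partial_tw&=\big[(xkg)*J+(kg)*(xJ)\big]*u+J*\big[kw+(kg)*(xu)-(xkg)*u\big]\\
&=(kw)*J+(kg)*(xw).
\end{align*}
This is the linearisation of \eqref{c1}, and so $w=\partial_\theta g$.
\end{proof}

Fix $q>0$ and set
\[
\zeta(t):=e^{M_0(f(t))x}u(t),\quad p(t):=\Phi(t,q),\quad \xi(t):=e^{-p(t)x}\zeta(t),\quad h(t):=e^{-p(t)x}kf(t).
\]
By \eqref{b4}, $M_0(f)-p$ has time derivative $-M_0(h)$. Thus \eqref{c2} becomes $\partial_t\xi=\A^*\xi$, where
\begin{equation}
\begin{split}
\A\chi(x)&:=\int b(x,y)\chi(x+y)\,h(\dd y)-\big(xM_0(h)+x^{-\alpha}\big)\chi(x),\\
b(x,y)&:=x-y+y^{1+\alpha}(x+y)^{-\alpha}.
\end{split} \label{c3}
\end{equation}
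We denote by $|\A|$ the operator obtained by replacing $b$ with $|b|$ in \eqref{c3}. The function $b$ changes sign when $\alpha>1$, but the next inequality holds for all $\alpha>0$.

\begin{lemma}\label{lemc2}
For $\varepsilon\in\{0,\beta\}$ and $x,y>0$,
\begin{equation}
|b(x,y)|\,(x+y)^{1+\varepsilon}\le x^{1+\varepsilon}\big(x+\varepsilon y+y^{1+\alpha}x^{-\alpha}\big). \label{c4}
\end{equation}
Consequently, $|\A|\,x^{1+\varepsilon}\le\varepsilon M_1(h)\,x^{1+\varepsilon}$.
\end{lemma}

\begin{proof}
By homogeneity, we may take $x=1$. Since $\varepsilon\le\min\{\alpha,1\}$,
\[
b\,(1+y)^{1+\varepsilon}=(1+y)^\varepsilon+\frac{y^{1+\alpha}}{(1+y)^{\alpha-\varepsilon}}-y^2(1+y)^\varepsilon\left[1-\frac{y^\alpha}{(1+y)^\alpha}\right]\le1+\varepsilon y+y^{1+\alpha}.
\]
If $\alpha\le1$, then $b\ge1-y+y^2/(1+y)>0$. Also, $b>0$ if $y\le1$. It remains to bound $-b$ when $\alpha>1$ and $y>1$, in which case $\beta=1$. We have $-b\le y-1$, which settles the case $\varepsilon=0$. Bernoulli's inequality further gives $-b\,(1+y)\le(\alpha-1)y-1$. Therefore
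\[
-b\,(1+y)^2\le\begin{cases}y^2-1&\text{if }1<\alpha\le2,\\ 2y^2+y-1\le1+y+y^3&\text{if }2<\alpha\le3,\\ (y-1)(1+y)^2\le y^4&\text{if }\alpha>3,\end{cases}
\]
and each of these bounds is at most $1+y+y^{1+\alpha}$. The last assertion follows from $M_{1+\alpha}(h)\le M_1(f)=1$.
\end{proof}

Since solutions may be singular measures, an estimate in total variation is not enough, and we also need derivative bounds for the dual equation. Put $\gamma:=\beta/4$.

\begin{lemma}\label{lemc3}
Let $\chi_1\in\mathcal{C}^4(0,\infty)$ vanish on $[L,\infty)$ and satisfy $|\chi_1(x)|\le x$. The solution to $\partial_t\chi+\A\chi=0$ on $[0,1]\times(0,\infty)$ with $\chi(1)=\chi_1$ which vanishes for $x\ge L$ satisfies
\begin{equation}
|\chi(t,x)|\le x,\qquad\int\chi_1\,\dd\xi(1)=\int\chi(0)\,\dd\xi(0). \label{c5}
\end{equation}
If, in addition, $|\chi_1(x)|\le x^{1+\beta}$ and $|\chi_1^{(4)}(x)|\le x^{-3}$, then
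\begin{equation}
|\partial_x^j\chi(0,x)|\le Cx^{1-j}\big(p(0)x\big)^\gamma,\qquad0\le j\le3, \label{c6}
\end{equation}
where $C$ depends only on $\alpha$ and $q$.
\end{lemma}

\begin{proof}
For $x_0>0$, the operator $\A$ is bounded on the space of $\mathcal{C}^4$-functions on $[x_0,\infty)$ vanishing on $[L,\infty)$, and it is continuous in time. This defines $\chi$, consistently in $x_0$. By comparison, $|\chi|\le\omega$ whenever $\omega>0$, $\partial_t\omega+|\A|\omega\le0$, and $|\chi_1|\le\omega(1)$. Lemma~\ref{lemc2} allows the choice $\omega=x$. The duality identity follows, since $\xi$ is continuous in $E_L$ and $|\partial_t\chi|/k$ is bounded on $(0,L]$.

Next, by the concavity of $P$ and \eqref{b4}, $M_1(h)=\partial_pP(t,p)\le P(t,p)/p=-p'/p$. As $p(1)\ge q$, we may also take $\omega=x(px/q)^\beta$. Hence
\begin{equation}
|\chi(t,x)|\le Cx\min\{1,px\}^\beta. \label{c7}
\end{equation}
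The function $v:=\partial_x^4\chi$ solves $-\partial_tv=\A v+S_1+S_2$, where
\[
S_1:=4\int\big[\partial_x^3\chi(x+y)-\partial_x^3\chi(x)\big]h(\dd y),\qquad S_2:=\int r(x+y)\,y^{1+\alpha}h(\dd y)-r(x),
\]
and $r:=\partial_x^4(k\chi)-kv$.

Suppose that, at some time $t\in(0,1]$, we have $|v|\le Nx^{-3}$ on $[x_0,\infty)$ with $N\ge1$. The Landau--Kolmogorov interpolation inequality on $[x,2x]$ and \eqref{c7} give
\begin{equation}
|\partial_x^j\chi(t,x)|\le CN^{3/4}x^{1-j}\min\{1,px\}^\gamma,\qquad x\ge x_0,\quad 0\le j\le3. \label{c8}
\end{equation}
We claim that there are $N_0>1$, $C_1>0$, and $\delta>0$, depending only on $\alpha$ and $q$, such that, if $N\ge N_0$, then
\begin{equation}
N|\A|x^{-3}+|S_1|+|S_2|\le C_1t^{\delta-1}Nx^{-3},\qquad x\ge x_0. \label{c9}
\end{equation}

Let $z:=x^2/(x+y)^2$. By \eqref{c4} with $\varepsilon=0$,
\[
|\A|x^{-3}\le-D_1-D_2,\qquad D_1:=x^{-2}\!\int(1-z^2)\,h(\dd y),\qquad D_2:=x^{-3-\alpha}\!\int(1-z^2)\,y\,f(\dd y).
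\]
We estimate $S_1$ in two ways. Integrating the bound on $v$ gives $|S_1|\le2Nx^{-2}\int(1-z)\,h(\dd y)$. Since $(1-z)^2\le4(y/x)^{1+\beta}$, it follows from \eqref{b2} that
\[
|S_1|-ND_1\le Nx^{-2}\int(1-z)^2h(\dd y)\le\frac{CN}{tx^3}\Big(\frac\sigma x\Big)^\beta .
\]
Alternatively, \eqref{c8} and the bound $M_0(h)\le C/(t\sigma)$ give
\[
|S_1|\le\frac{CN}{tx^3}\Big(\frac x\sigma\Big)^{1+\gamma}(\sigma p)^\gamma .
\]
Taking a weighted geometric mean of the two bounds, we obtain
\[
|S_1|-ND_1\le\frac{CN}{tx^3}(\sigma p)^{\beta\gamma/(1+\beta+\gamma)}.
\]
As for $S_2$, Leibniz's formula, \eqref{c8}, and $M_{1+\alpha}(h)\le1$ yield
\[
|S_2|\le CN^{3/4}x^{-3-\alpha}\min\{1,px\}^\gamma.
\]
If $x\le\varepsilon_0\sigma$, then $D_2\ge x^{-3-\alpha}/4$ by \eqref{b2}, so that $|S_2|\le ND_2$ when $N_0$ is large enough. If $x>\varepsilon_0\sigma$, then $|S_2|\le CN(\sigma p)^\gamma/(tx^3)$ because $\gamma\le\alpha$. Finally, $\sigma p\le C\sqrt\sigma$ by \eqref{b5}, and \eqref{c9} is proved.

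Now set $N(t):=N_0\exp\big(2C_1(1-t^\delta)/\delta\big)$. We have $x^3|v|<N$ at $t=1$. Suppose that equality holds somewhere in $(0,1)\times[x_0,L]$, and consider such a point with $t$ maximal. There, $-\partial_t|v|\ge-N'x^{-3}=2C_1t^{\delta-1}Nx^{-3}$. On the other hand, $-\partial_t|v|$ does not exceed the left-hand side of \eqref{c9}, a contradiction. Hence $x^3|v|\le N(0)$, and \eqref{c6} follows from \eqref{c8} by letting $t\to0$ and $x_0\to0$.
\end{proof}

We can now compare $f^0(1)$ and $f^1(1)$. Let $R^\theta:=\sum_{n\ge0}(xf^\theta(0))^{*n}$ be the renewal measure of the initial mass distribution. For $i\in\{0,1\}$, set
\[
Z^{i,\theta}:=F^i*R^\theta,\qquad F^i(x):=\frac12\int\big[y^2-(y-x)_+^2\big]f^i(0,\dd y).
\]
The function $Z^{i,\theta}$ is non-negative and non-decreasing, and
\begin{equation}
\int_0^\infty e^{-px}Z^{i,\theta}(x)\,\dd x=\frac{\Psi^i(0,p)}{p^3\,\partial_p\Psi^\theta(0,p)},\qquad p>0. \label{c10}
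\end{equation}

\begin{proposition}\label{propc}
Let $0<q<q_*$ and $p^\theta:=\Phi^\theta(0,q)$. There is $C$, depending only on $\alpha$, $q$, and $q_*$, such that
\begin{multline}
\left|\log\frac{\partial_q\Phi^1(1,q)}{\partial_q\Phi^1(1,q_*)}-\log\frac{\partial_q\Phi^0(1,q)}{\partial_q\Phi^0(1,q_*)}\right|\\
\le C\int_0^1\!\!\int_0^\infty\big|Z^{1,\theta}-Z^{0,\theta}\big|(x)\,(p^\theta x)^\gamma e^{-p^\theta x/2}\,\frac{\dd x}{x^2}\,\dd\theta. \label{c11}
\end{multline}
\end{proposition}

\begin{proof}
\textit{Step 1: integrability.} Let $d:=M_0(f^1(0))-M_0(f^0(0))$. By construction,
\begin{equation}
\zeta(0)=-R^\theta*\big(f^1(0)-f^0(0)-d\,xf^\theta(0)\big). \label{c12}
\end{equation}
For each $p>0$, $\int e^{-px}\,\dd|\zeta(0)|$ is thus bounded uniformly in $\theta$. By \eqref{c5}, $\int x\,\dd|\xi(1)|\le\int x\,\dd|\xi(0)|$. This is true for all values of $q$, and $\Phi^\theta(1,q)\to0$ uniformly in $\theta$ as $q\to0$ by \eqref{b5}. Using Lemma~\ref{lemc1} for $x\le1$, we conclude that $\int e^{-px}\,\dd|\zeta(1)|$ is also bounded uniformly in $\theta$ for each $p>0$.

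\textit{Step 2: differentiation in $\theta$.} For $s<M_0(f^\theta(1))$, let $\Gamma(\theta,s):=\int e^{sx}g^\theta(1,\dd x)-s$. Step~1 and the continuity of $M_0(f^\theta(1))$ allow us to differentiate under the integral, and Lemma~\ref{lemc1} gives $\partial_\theta\Gamma=\partial_s\Gamma\int e^{sx}u(1,\dd x)$. Now $\Gamma(\theta,M_0(f^\theta(1))-p)=\Psi^\theta(1,p)$. By the implicit function theorem,
\[
\partial_\theta\big[\Phi^\theta(1,q)-M_0(f^\theta(1))\big]=\int e^{-\Phi^\theta(1,q)x}\,\zeta(1,\dd x).
\]
We differentiate with respect to $q$ and subtract the same identity at $q_*$ to obtain
\begin{equation}
\partial_\theta\log\frac{\partial_q\Phi^\theta(1,q)}{\partial_q\Phi^\theta(1,q_*)}=-\int x\big(1-e^{-\tau x}\big)\,\xi(1,\dd x), \label{c13}
\end{equation}
where $\tau:=\Phi^\theta(1,q_*)-\Phi^\theta(1,q)\in(0,C]$.

\textit{Step 3: duality.} Let $\eta$ be a smooth function equal to $1$ near $0$ and vanishing on $[1,\infty)$. Up to a constant factor independent of $L$ and $\theta$, the function $\chi_1(x):=x(1-e^{-\tau x})\eta(x/L)$ satisfies all the assumptions of Lemma~\ref{lemc3}. Thus $\psi(x):=e^{-p^\theta x}\chi(0,x)$ satisfies $\psi(0)=0$ and
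\[
\int\chi_1\,\dd\xi(1)=\int\psi\,\dd\zeta(0),\qquad|\psi'''(x)|\le Cx^{-2}(p^\theta x)^\gamma e^{-p^\theta x/2}.
\]
Taylor's formula $\psi(y)=-\frac12\int_y^\infty(x-y)^2\psi'''(x)\,\dd x$ holds for all $y\ge0$, and so
\[
\int\psi\,\dd\zeta(0)=-\int_0^\infty\psi'''Z\,\dd x,\qquad Z(x):=\frac12\int_{[0,x]}(x-y)^2\big(\zeta(0)+d\,\delta_0\big)(\dd y).
\]
By \eqref{c12}, the Laplace transform of $\zeta(0)+d\,\delta_0$ is $(\Psi^0-\Psi^1)(0,p)/\partial_p\Psi^\theta(0,p)$. Hence $Z=Z^{0,\theta}-Z^{1,\theta}$ by \eqref{c10}. It remains to let $L\to\infty$ and to integrate \eqref{c13} over $\theta\in(0,1)$.
\end{proof}

\section{Uniqueness and Convergence}\label{sec4}

\begin{proposition}\label{propd}
Let $k(x)=x^{-\alpha}$. Two solutions which emerge from dust and have the same exponent are equal. So are two solutions with the same initial condition.
\end{proposition}

\begin{proof}
Let $f^0$ and $f^1$ be the two solutions and $\Psi$ their common exponent. We first choose times $s_n^0,s_n^1\to0$ and numbers $\ell_n>0$ such that the regular solutions $f_n^i:=f^i(s_n^i+\cdot)$ satisfy
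\begin{equation}
\Psi_n^i(0,\ell_np)\longrightarrow\Psi(p),\qquad p>0,\quad i\in\{0,1\}. \label{d1}
\end{equation}
In the first case, Lemma~\ref{lemb2} and continuity in time allow us to take $\ell_n=n=\Phi^i(s_n^i,1)$ for large $n$. In the second case, we take $s_n^i=1/n$ and $\ell_n=\Phi^{in}(1)$.

We apply Proposition~\ref{propc} to $f_n^0$ and $f_n^1$. Since $\Psi_n^\theta(0,\cdot)$ is affine in $\theta$, \eqref{d1} implies that $p_n^\theta/\ell_n\to\Psi^{-1}(q)$ uniformly in $\theta$. Set $z_n^{i,\theta}(x):=\ell_nZ_n^{i,\theta}(x/\ell_n)$. With constants independent of $n$, the right-hand side of \eqref{c11} is at most
\begin{equation}
C\int_0^1\!\!\int_0^\infty\big|z_n^{1,\theta}-z_n^{0,\theta}\big|(x)\,x^{\gamma-2}e^{-cx}\,\dd x\,\dd\theta. \label{d2}
\end{equation}
By \eqref{c10}, \eqref{d1}, and convexity, the Laplace transform of $z_n^{i,\theta}$ converges to $\Psi(p)/(p^3\Psi'(p))$, which does not depend on $i$. These functions being monotone, the continuity theorem \cite[XIII.1]{Fe71} shows that $z_n^{1,\theta}-z_n^{0,\theta}\to0$ almost everywhere.

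To dominate the integrand, we use monotonicity, \eqref{c10} at $p=\ell_n/x$, and the inequality $p\,\partial_p\Psi_n^\theta\ge\Psi_n^\theta$. They give
\[
0\le z_n^{i,\theta}(x)\le e\,x\,\frac{\Psi_n^i(0,\ell_n/x)}{\Psi_n^\theta(0,\ell_n/x)} .
\]
The last quotient is at most $1/\min\{\theta,1-\theta\}$. By \eqref{b3} and \eqref{d1}, it is also at most $C\max\{x,1/x\}$. The integrand in \eqref{d2} is therefore bounded by the integrable function
\[
C\min\{\theta,1-\theta\}^{\gamma/2-1}\max\{x,1/x\}^{\gamma/2}\,x^{\gamma-1}e^{-cx},
\]
and \eqref{d2} tends to zero.

Since $f_n^i(1)\to f^i(1)$, we conclude that $\partial_q\Phi^1(1,q)/\partial_q\Phi^0(1,q)$ does not depend on $q$. This quotient tends to $1$ as $q\to\infty$, and $\Phi^i(1,0)=0$. Hence $f^0(1)=f^1(1)$. The scaling \eqref{a4} preserves the assumptions and gives the equality at all times.
\end{proof}

We shall use the following consequences of \eqref{a4}. If $f$ is a solution for the rate $k$, then $f_a$ is a solution for the rate $k_a(x):=a^\alpha k(ax)$, which also satisfies \eqref{a5}, and
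\begin{equation}
\Phi_a(t,q)=a\Phi(a^\alpha t,q/a),\qquad T_{f_a}(q)=\frac{T_f(q/a)}{T_f(1/a)}. \label{d3}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm3}]
The map is well defined and onto by Lemma~\ref{lemb2} and Proposition~\ref{propb}, and one-to-one by Proposition~\ref{propd}. Its bicontinuity then follows from Lemma~\ref{lemb3}. The formula for $\Psi_{f_a}$ is \eqref{d3}.
\end{proof}

By Theorem~\ref{thm3}, for each $\rho\in(0,1]$ there is a unique solution with exponent $p^{1+\rho}$, and it is invariant under \eqref{a4}. We define $\varphi_\rho$ as its value at $t=1$.

\begin{proof}[Proof of Theorem~\ref{thm2}]
The function $(\Psi^{in})''$ is the Laplace transform of $x^2f^{in}$. By Karamata's Tauberian theorem and the monotone density theorem \cite[Section~1.7]{BGT87}, \eqref{a6} holds if and only if $\Psi^{in}$ is regularly varying at $0$ with index $1+\rho$. By \eqref{b7}, this means that $T_f$ is regularly varying at $0$ with index $1/(1+\rho)$.

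Assume \eqref{a6}. Then $\Psi_{f_a}(p)\to p^{1+\rho}$ as $a\to\infty$ by \eqref{d3}, while $k_a(x)\to x^{-\alpha}$ locally uniformly. Lemma~\ref{lemb3} and Theorem~\ref{thm3} imply that $f_a(1)\to\varphi_\rho$.

Conversely, assume that $f_{\sigma(t)}(1)$ converges to a measure of mass one. Then $\sigma\Phi(t,q/\sigma)$ converges to a function $\Phi_\infty(q)$ such that $\Phi_\infty(q)/q\to\infty$ as $q\to0$. Let $r,s\in(0,1]$. We apply \eqref{b6} with $(q,q_*)=(sr/\sigma,r/\sigma)$ and let $t\to\infty$ to find
\[
\limsup_{q\to0}\left|\log\frac{T_f(sq)}{T_f(q)}-\log\frac{\Phi_\infty(sr)}{\Phi_\infty(r)}\right|\le Cr^{\beta/2}.
\]
As $r$ is arbitrary, $T_f(sq)/T_f(q)$ converges as $q\to0$. Thus $T_f$ is regularly varying at $0$, and its index lies in $[1/2,1]$ by \eqref{b3}. If the index were $1$, the choice $r=1$ would give $\Phi_\infty(s)\le Cs\,\Phi_\infty(1)$ for all $s\le1$, which is impossible. Hence \eqref{a6} holds for some $\rho\in(0,1]$.
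\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
If $f_a=f$ for all $a>0$, then $T_f$ is multiplicative by \eqref{d3}. So $\Psi_f$ is a power belonging to $\LL$, that is, $\Psi_f(p)=p^{1+\rho}$ with $\rho\in(0,1]$. The scaling profiles are thus exactly the $\varphi_\rho$.

For such a solution, \eqref{b6} shows that $q^{-1/(1+\rho)}\Phi(1,q)$ has a finite positive limit as $q\to0$. By convexity, so does $p^{-\rho}\partial_p\Psi(1,p)$ as $p\to0$. When $\rho<1$, the Tauberian theorem \cite[Corollary~8.1.7]{BGT87} gives the stated tail behaviour. Moreover, $\Phi(t,q)=\Phi(1,\sigma q)/\sigma$, so that \eqref{b4} at $t=1$ reads
\[
1-\frac{q\,\partial_q\Phi}{\Phi}=\alpha\,\frac{P(1,\Phi)}{\Phi}.
\]
Letting $q\to0$ gives $\alpha M_{1-\alpha}(\varphi_\rho)=\rho/(1+\rho)$.

Next, $\varphi=\varphi_\rho$ satisfies
\[
(x^2\varphi)'=\alpha x\big[k\varphi+M_{-\alpha}(\varphi)\,x\varphi-(k\varphi)*(x\varphi)\big]
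\]
in the sense of distributions. This shows first that $\varphi$ is a function, and then that it is continuous. All its negative moments are finite by Lemma~\ref{lemb1}, so that an integration from $0$ gives $\varphi(x)=O(x^n)$ as $x\to0$ for every $n$. The right-hand side is then continuous, and $\varphi\in\mathcal{C}^1(0,\infty)$.

It remains to bound the higher moments of $\varphi_1$. Let $f$ be the solution with $f^{in}=\delta_1$. Its moments are locally bounded in time, as $K\le x+y$ on its support. Since $T_f(q)$ is comparable to $\sqrt q$ for $q\le1$, \eqref{b6} gives $\Phi(t,q)\ge c\sqrt{q/\sigma}$ for $q\le1/\sigma\le1$. Hence $M_2(f(t))\le C\sigma$ for $t\ge1$.

Chebyshev's inequality for the probability measure $xf$ gives $M_{j-\alpha}\le M_jM_{1-\alpha}$ for $j\ge1$. From $M_n'=\sum_{j=1}^{n-1}\binom nj M_{n+1-j}M_{j-\alpha}$ we deduce that $Y_n:=M_n/M_2^{n-1}$ satisfies
\[
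Y_n'\le M_{1-\alpha}\Big[-(n-2)Y_n+\sum_{j=2}^{n-1}\binom njY_jY_{n+1-j}\Big],\qquad n\ge3.
\]
As $Y_2=1$, each $Y_n$ is bounded by induction. Thus $\sigma^{1-n}M_n(f(t))$ is bounded for $t\ge1$, and $M_n(\varphi_1)<\infty$ by Theorem~\ref{thm2} and Fatou's lemma.
\end{proof}

\end{document}
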